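\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{A block Toeplitz operator without invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}

\medskip

We construct a bounded $4\times4$ matrix function on the unit circle whose Toeplitz operator on $H^2(\C^4)$ has no non-trivial closed invariant subspace. Thus the invariant subspace problem for Toeplitz operators has a negative solution for matrix symbols of finite size. The same follows for block Hankel operators and for Wiener--Hopf systems.

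\section{Introduction}

{\bf Notations}: $\D$ is the unit disc, $\T$ is its boundary, $\zeta$ is the independent variable and $M_n$ is the algebra of complex $n\times n$ matrices. By $P$ we denote the Riesz projection, and $Q=1-P$; both act entrywise on columns, rows and matrices. The Toeplitz operator with symbol $\Phi\in L^\infty(\T;M_n)$ acts on $H^2(\C^n)$ by $T_\Phi x=P(\Phi x)$. We write $\oint f$ for the coefficient of $\zeta^{-1}$ in the Fourier series of $f$, and $\cK_B=H^2\ominus BH^2$ for the model space of an inner function $B$. An operator is {\it transitive} if it has no non-trivial closed invariant subspace.

\medskip

It is an old question whether a Toeplitz operator must have an invariant subspace. For scalar symbols there are affirmative answers under additional assumptions. Peller \cite{Pe} treated continuous symbols which satisfy a Dini type condition and whose range lies, near one of its points, on a Lipschitz arc. M\"uller and Tomilov \cite{MT} treated Toeplitz operators whose spectrum contains the boundary of its convex hull; their paper also surveys the subject.

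A transitive operator on a Hilbert space was recently constructed in \cite{Cl}; see \cite{Tao} for an exposition. Such operators can be quasinilpotent and quasidiagonal \cite{Ba}, and can have positive matrices \cite{Pos}. As far as we know, no transitive Toeplitz or Hankel operator has been found, whatever the size of the symbol. We prove the following.

\begin{theorem}\label{main}
There is $\Phi\in L^\infty(\T;M_4)$ with $\Phi^2=0$ such that $T_\Phi$ is quasinilpotent and transitive.
\end{theorem}

In particular, there is a transitive operator on $\ell^2$ whose matrix satisfies $a_{i+4,j+4}=a_{ij}$ for all $i,j$. The case of scalar symbols is not decided here.

To state the result from which Theorem \ref{main} will be derived, put $H=H^2(\C^2)$ and $H_-=L^2(\T;\C^2)\ominus H$. With $\varphi\in L^\infty(\T;M_2)$ we associate the operators
\begin{equation}\label{ops}
\Gamma_+=P\varphi|_{H_-},\qquad \Gamma_-=Q\varphi|_H,\qquad
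K=\Gamma_+\Gamma_-=T_{\varphi^2}-T_\varphi^2,\qquad
T=\begin{pmatrix}0&1\\K&0\end{pmatrix}.
\end{equation}
The transposes $\Gamma_\pm^\top$ with respect to the bilinear form $\oint x^\top y$ are the corresponding operators for $\varphi^\top$. Primes and indices on a symbol pass to all objects associated with it.

\begin{theorem}\label{root}
There is $\varphi\in L^\infty(\T;M_2)$ for which $\Gamma_+$ and $\Gamma_-$ are injective and have dense ranges, and $T$ is quasinilpotent and transitive.
\end{theorem}

The general scheme of the proof is that of \cite{Cl}, as described in \cite{Tao}. A nilpotent operator is repeatedly replaced by a small perturbation of a direct sum of its copies, in such a way that polynomials act almost independently on two distinguished copies. The use of a rescaled power of the new operator to reproduce the old one on these copies comes from the model of \cite{Sq}; see the description in \cite[Section 1.e]{BO}. Transitive operators with intransitive square, of which our $T$ is one, also appear in \cite{Sq}. We use none of the theorems of these papers.

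The difficulty is to stay in the class (\ref{ops}), where only few perturbations are available. We produce copies by composing the symbol with a Blaschke product. To first order, a change of the symbol then couples the copies by truncated Toeplitz operators, and for suitable Blaschke products these are close to symmetric Jacobi matrices. The symmetry is an obstacle, since we need one copy to precede another in a chain of invariant subspaces. We overcome it by keeping two Jordan blocks throughout. A separate step enlarges the range of $K$, so that in the limit it is dense.

\section{Preliminary results}

Let $\varphi$ be a rational $2\times2$ symbol without poles on $\T$. Put
$$V=\Gamma_+H_-,\qquad A=K|_V.$$
The space $V$ is finite-dimensional. It is invariant under the backward shift $S^*$, since $S^*\Gamma_+y=\Gamma_+(y/\zeta)$. The same holds for the space $V^r$ of rows $P(y\varphi)$, $y^\top\in H_-$. For matrix functions $u,w$ let $u\otimes w$ be the operator $y\mapsto u\oint wy$. If $X\in\End V$, then $X\Gamma_+=\sum u_i\otimes w_i$ with $u_i\in V$, $w_i\in V^r$, and we define the $2\times2$ function $D(X)=\sum u_iw_i$. It is holomorphic on $\overline\D$, and
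\begin{equation}\label{trace}
\tr\big(X\Gamma_+Q\psi|_V\big)=\oint\tr\big(D(X)\psi\big),\qquad \psi\in L^\infty(\T;M_2).
\end{equation}

A nilpotent operator has {\it type} $(d,d)$ if it has exactly two Jordan blocks, both of size $d$. If $A$ is such an operator, we arrange a Jordan basis as the columns of $2\times2$ functions $u_0,\dots,u_{d-1}$, where $u_j=A^ju_0$, and write
$$\Gamma_+=\sum_{j<d}u_j\otimes w_j,\qquad U=u_{d-1},\qquad W=w_0.$$
A matrix $c\in M_2$ acts on $V$ by $u_jv\mapsto u_jcv$, $v\in\C^2$. This identifies the commutant of $A$ with $M_2(R)$, where
$$R=\C[z]/(z^d)$$
and $z$ stands for $A$. We have $D(A^lc)=\sum_ju_{j+l}\,c\,w_j$. The idempotent $\diag(1,0)$ of the commutant is denoted by $e$.

Let us call $\varphi$ {\it admissible of order} $d$ if

\smallskip
(A1) $A$ has type $(d,d)$ and $\rank\Gamma_-=2d-2$;

(A2) neither $\det U$ nor $\det W$ vanishes identically;

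(A3) if $X,X'$ commute with $A$ and $D(X)+\zeta D(X')=0$, then $X=X'=0$.
\smallskip

\noindent An admissible symbol is always taken together with a Jordan basis. For example, $\varphi=\zeta I$ is admissible of order $1$: here $V=\C^2$, $\Gamma_-=0$ and $D(c)=c$.

We use the standard fact that, for a $2\times2$ function $F$ holomorphic on $\overline\D$ with $\det F\not\equiv0$, the codimension of $\overline{FH}$ in $H$ equals the number of zeros of $\det F$ in $\D$. If $F$ is invertible on $\T$, this number is also $\dim Q(F^{-1}H)$.

\begin{lemma}\label{degree}
(a) Let $V\subset H$ be an $S^*$-invariant subspace of dimension $n$, and let $U$ be a $2\times2$ function with columns in $V$ and $\det U\not\equiv0$. Then $\det U$ has at most $n-2$ zeros in $\D$. If it has $n-2$, then $U^{-1}/\zeta$ and all $U^{-1}x$, $x\in V$, are holomorphic on $\{|\zeta|\ge1\}\cup\{\infty\}$.

(b) If $\varphi$ satisfies (A1) and (A2), then $Q(\varphi U)=Q(W\varphi)=0$, each of $\det U$, $\det W$ has $2d-2$ zeros in $\D$, and $\Gamma_-H=\Gamma_-V=Q(W^{-1}H)$.
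\end{lemma}

\begin{proof}
(a) The polynomial $q=\det(1-\zeta S^*|_V)$ has no zeros in $\overline\D$. For $x\in V$, the vector $x(\zeta)$ is the value at $0$ of $(1-\zeta S^*)^{-1}x$. So $qx$ is a polynomial of degree at most $n-1$. By Jacobi's formula for the minors of an inverse matrix, $q\det[x,y]$ is a polynomial of degree at most $n-2$ for $x,y\in V$. This gives the bound. If it is attained, then $q\det U$ has degree exactly $n-2$ and no zeros outside $\D$, and Cramer's rule gives the rest.

(b) Since $\rank A=\rank\Gamma_-$, we have $\Gamma_-H=\Gamma_-V$ and $\Gamma_-U=0$. The vectors of $\Gamma_+\Gamma_-H=AV$ have no $u_0$-component, which means that $Q(W\varphi)=0$. Thus $\Gamma_-$ vanishes on $UH$ and $\Gamma_-^\top$ vanishes on $W^\top H$. Hence both determinants have at least $2d-2$ zeros in $\D$, and by (a) exactly that many. Finally $W\Gamma_-H\subset H$, so $\Gamma_-H\subset Q(W^{-1}H)$, and the dimensions agree.
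\end{proof}

The next lemma enlarges the ranges of $\Gamma_\pm$. The perturbation in its proof has the linear fractional form known in control theory as the Youla parametrization \cite{YJB}.

\begin{lemma}\label{enlarge}
Let $\varphi$ be admissible, $\lambda\in\D$ and $\delta>0$. There is an admissible $\varphi'$ with
$$\|\varphi'-\varphi\|_\infty<\delta,\qquad \|e'K'-eK\|<\delta,$$
such that for each unit vector $v\in\C^2$ the function $v/(\zeta-\lambda)$ is within $\delta$ of the ranges of $\Gamma'_-$ and $\Gamma_-'^\top$, and $v/(1-\lambda\zeta)$ is within $\delta$ of the ranges of $\Gamma'_+$ and $\Gamma_+'^\top$.
\end{lemma}

\begin{proof}
Moving $\lambda$ slightly, choose $\mu\in\D$, $\mu\ne\lambda$, so that $\lambda\mu\neq0$, all $u_j,w_j$ are finite at $1/\lambda$ and $1/\mu$, and $U,W$ are invertible at these points. Put
$$s=(\zeta-\lambda)(\zeta-\mu),\qquad s_*=(1-\lambda\zeta)(1-\mu\zeta).$$

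We first change $\Gamma_-$, using only (A1) and (A2). By Lemma \ref{degree}(b) there is $U_1$ with columns in $V$ such that $Q(W^{-1}+\varphi U_1)=0$. For small $\tau\ne0$ set
$$\Delta=\tau W^{-1}(sU+\tau U_1)^{-1},\qquad \tilde\varphi=\varphi+Q\Delta.$$
Then $\tilde\Gamma_+=\Gamma_+$, and $\|\tilde\varphi-\varphi\|_\infty=O(\tau)$, because $\Delta=O(\tau)$ on an annulus around $\T$. For $x\in V$ and $w\in V^r$ the function
$$w\Delta x=\tau(wW^{-1})(s+\tau U^{-1}U_1)^{-1}(U^{-1}x)$$
is holomorphic for $|\zeta|\ge1$ and is $O(\zeta^{-2})$, by Lemma \ref{degree}(a). Hence $\oint w\Delta x=0$, that is, $\Gamma_+\tilde\Gamma_-|_V=A$.

The function $(\varphi+\Delta)(sU+\tau U_1)=s\varphi U+\tau(\varphi U_1+W^{-1})$ is holomorphic in $\D$. By Rouch\'e's theorem $\det(sU+\tau U_1)$ has $2d+2$ zeros there, so $\rank\tilde\Gamma_-\le2d+2$. On the other hand,
$$\tau^{-1}\tilde\Gamma_-(Ux)\to Q(W^{-1}x/s)\qquad(x\in H,\ \tau\to0).$$
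These limits fill a space $L$ of dimension $2d+2$. Therefore $\tilde V=\tilde\Gamma_-H$ has dimension $2d+2$ and tends to $L$. The space $L$ contains all $v/(\zeta-\lambda)$. The same computation for rows shows that these functions are also approximated by the range of $\tilde\Gamma_-^\top$.

We have $\Gamma_+L\supset AV$. Moreover, the $u_0$-coordinate of $\Gamma_+Q(W^{-1}x/s)$ is $\oint x/s$, which is arbitrary. So $\Gamma_+L=V$, and we can choose $\tilde u_0$ with columns in $\tilde V$, bounded as $\tau\to0$, with $\Gamma_+\tilde u_0=u_0$. Put $\tilde u_{j+1}=\tilde\Gamma_-u_j$ for $j<d$. Then $\Gamma_+\tilde u_j=u_j$ for $j<d$, while $\tilde u_d=\Delta U$ and $\Gamma_+\tilde u_d=0$. Thus $\tilde u_0,\dots,\tilde u_d$ is a Jordan basis for $\tilde\Gamma_-\Gamma_+|_{\tilde V}$, which has type $(d+1,d+1)$. Write $\tilde\Gamma_-=\sum\tilde u_j\otimes\tilde w_j$. Multiplying this identity by $\Gamma_+$ on either side, we get
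\begin{equation}\label{rows}
\tilde w_j=Q(w_j\tilde\varphi),\qquad P(\tilde w_{j+1}\tilde\varphi)=w_j\qquad(j<d).
\end{equation}
In particular $\tilde w_0=W\Delta$, and
\begin{equation}\label{ends}
\tau^{-1}\tilde u_d\to W^{-1}/s,\qquad \tau^{-1}\tilde w_0\to U^{-1}/s
\end{equation}
uniformly on $\T$.

The map $x\mapsto\zeta^{-1}x(1/\zeta)$ interchanges $H$ and $H_-$ and preserves the bilinear form. So we have shown that $\tilde\varphi(1/\zeta)$ satisfies (A1) and (A2) with $d+1$ in place of $d$. Apply the same construction to it, with a parameter $\tau'$, and return to the original variable. We obtain a symbol $\varphi'$ which satisfies (A1) and (A2) with $d+2$ in place of $d$, has $\Gamma'_-=\tilde\Gamma_-$, and has the required ranges. For $j\le d$ we have $u'_{j+1}=\Gamma'_+\tilde u_j$ and $w'_j=P(\tilde w_j\varphi')$. Let $\tau'\to0$ with $\tau$ fixed. Then $u'_0$ stays bounded and, by (\ref{rows}) and (\ref{ends}),
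$$u'_{j+1}\to u_j,\quad w'_{j+1}\to w_j\quad(j<d),\qquad
u'_{d+1}/\tau'\to\tilde w_0^{-1}/s_*,\quad w'_0/\tau'\to\tilde u_d^{-1}/s_*.$$
Since $\Gamma'_+\to\Gamma_+$, it follows that $u'_{d+1}\otimes w'_{d+1}\to0$, so $\tau'w'_{d+1}\to0$. Consequently $e'\Gamma'_+\to e\Gamma_+$. Letting first $\tau'\to0$ and then $\tau\to0$, we obtain $e'K'\to eK$ and, for $c\in M_2$ and $l<d$,
$$D'(A'^lc)\to D(A^lc),\qquad
\frac{\tau}{\tau'}D'(A'^dc)\to\frac{2s}{s_*}UcW,\qquad
\frac{\tau^2}{\tau'^2}D'(A'^{d+1}c)\to\frac{s^2}{s_*^2}UcW.$$
Linear independence is an open condition, so it suffices to check (A3) for these limits. Suppose that
$$\frac{s^2}{s_*^2}U(c_1+\zeta c_2)W+\frac s{s_*}U(c_3+\zeta c_4)W+D(X)+\zeta D(X')=0.$$
The double poles at $1/\lambda$ and $1/\mu$ give $c_1=c_2=0$. The simple poles then give $c_3=c_4=0$, and (A3) for $\varphi$ gives $X=X'=0$.
\end{proof}

We turn to Jacobi matrices. Let $f_0,\dots,f_{m-1}$ be the standard basis of $\C^m$, let $a=f_{m-2}$, $b=f_{m-1}$, and let $P_a,P_b$ be the projections onto these two vectors. A {\it block Jacobi matrix} is a tridiagonal $m\times m$ matrix with $p\times p$ blocks, with diagonal blocks $\alpha_0,\dots,\alpha_{m-1}$ and with the {\it same} block $\beta_j$ in the positions $(j-1,j)$ and $(j,j-1)$. The $\beta_j$ are its {\it links}. For $p=1$ we omit the word ``block''. The norm of a vector or matrix over $R$ is the sum of the norms of its coefficients, and $Y_0$ denotes the constant coefficient of $Y$.

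Let $\iota v=v\otimes f_0$, $v\in\C^p$. Let $Y$ be any $pm\times pm$ matrix over $R$ for which the columns of $\iota,Y\iota,\dots,Y^{m-1}\iota$ form a basis; this holds near each block Jacobi matrix with invertible links. Define $G(Y)=(G_k)\in M_p(R)^m$ by
$$Y^m\iota=\sum_{k<m}Y^k\iota\, G_k.$$
Then $G(Y)=0$ if and only if $Y^m=0$. For $p=1$ the $G_k$ are, up to sign, the coefficients of the characteristic polynomial.

Call a complex matrix $\beta$ {\it regular} if no two of its eigenvalues, equal or not, have zero sum. For a block matrix $X$ put $\sigma_{2j}(X)=X_{jj}$ and $\sigma_{2j-1}(X)=X_{j-1,j}+X_{j,j-1}$.

\begin{lemma}\label{submersion}
Let $Y$ be a block Jacobi matrix over $R$ with $Y_0^m=0$. Suppose that the links $\beta_j$ of $Y_0$ are invertible, and are regular for $j\le m/2$.

(a) If a complex matrix $X$ commutes with $Y_0$ and $\sigma_n(X)=0$ for $n<m$, then $X=0$.

(b) As a function of the first $m$ of the blocks $\alpha_0,\beta_1,\alpha_1,\beta_2,\dots$, the map $G$ has surjective differential at $Y$.
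\end{lemma}

\begin{proof}
(a) Let $n<m$ and suppose that $X_{ij}=0$ for $i+j<n$. Commutation gives $\beta_{i+1}X_{i+1,j}=X_{i,j+1}\beta_{j+1}$ for $i+j=n-1$. So all $X_{ij}$ with $i+j=n$ vanish if one of them does. For $n=2j$ we have $X_{jj}=0$. For $n=2j-1$ we get $\beta_jX_{j,j-1}+X_{j,j-1}\beta_j=0$, whence $X_{j,j-1}=0$. By induction $X\iota=0$, and therefore $X=0$.

(b) The differential is $R$-linear, so it suffices to prove surjectivity modulo $z$, that is, at $Y_0$. On the space of all complex matrices $G$ is a submersion, as the image of $Y_0^{m-1}\iota$ may be changed at will. Near $Y_0$ it vanishes on the similarity orbit of $Y_0$, which has codimension $p^2m$. Thus the kernel of its differential consists of the commutators with $Y_0$. The annihilator of this kernel under the trace pairing is the commutant of $Y_0$. By (a), the kernel and the indicated directions together span all matrices.
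\end{proof}

\begin{lemma}\label{jacobi}
For $d\ge1$ and $\delta>0$ there are an odd $m\ge7$, a number $\Lambda\ge1$ and a Jacobi matrix $Y$ over $R$, with invertible links and $Y^m=0$, such that

(a) $\|Y-z(P_a+2P_b)\|<\delta$ and $\Lambda\|\beta_{m-1}\|<\delta$;

(b) a vector $\xi$ spanning $\ker Y_0$ has non-zero coordinates, the ratios $y_j=-\xi_{j-1}/\xi_j$ lie in the open upper half-plane for $j\le m-2$, and $y_{m-1}$ is real;

(c) the space $M=\diag(1,\dots,1,\Lambda^{-1})\,Y^{2d}R^m$ satisfies
$$\|P_bx\|\le\delta\|x\|\quad(x\in M),\qquad \dist(ra,M)\le\delta\|r\|\quad(r\in R).$$
\end{lemma}

\begin{proof}
Choose complex numbers $c_0,\dots,c_{m-1}$ with $\sum_ic_i^j=0$ for $1\le j<d$, as follows. The last two are $1$ and $2$. Before them put the roots, each repeated $N$ times, of the monic polynomial of degree $d-1$ whose roots have power sums $-(1+2^j)/N$, $1\le j<d$. For large $N$ these roots have modulus less than $\delta/2$. At the beginning put at least $6d$ zeros, making $m$ odd. By Newton's identities, $\prod_i(t-c_iz)=t^m$ in $R[t]$.

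We start with the $1\times1$ zero matrix and add one row and one column at a time. Suppose that we have a Jacobi matrix of size $k$ with invertible links and characteristic polynomial $\chi=\prod_{i<k}(t-c_iz)$. We seek one of size $k+1$ with characteristic polynomial $(t-c_kz)\chi$, last link $\beta$ and last diagonal entry $\alpha=c_kz+\gamma$, where $\gamma\ne0$ is a small number. Let $\chi_1,\chi_2$ be the characteristic polynomials of its leading corners of sizes $k$ and $k-1$. The requirement $(t-\alpha)\chi_1-\beta^2\chi_2=(t-c_kz)\chi$ reads
\begin{equation}\label{add}
\beta^2=-\frac{\gamma\chi(\alpha)}{\chi_2(\alpha)},\qquad
\chi_1=\chi+\frac{\gamma\chi+\beta^2\chi_2}{t-\alpha}.
\end{equation}
If the leading corner is close to the old matrix, then $\chi_2(\alpha)$ is invertible, because consecutive characteristic polynomials of a complex Jacobi matrix with non-zero links have no common root. After substitution of $\beta^2$, the last fraction in (\ref{add}) is a polynomial of degree less than $k$. It is holomorphic in $\gamma$ and in the corner, and vanishes for $\gamma=0$. By Lemma \ref{submersion}(b) and the implicit function theorem, (\ref{add}) has a solution whose leading corner depends holomorphically on $\gamma$ and equals the old matrix at $\gamma=0$.

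Since $\chi(\alpha)=\gamma^k\prod_{i<k}(1+(c_k-c_i)z/\gamma)$, the element $\beta^2$ has an invertible square root $\beta$, and for each integer $n$
\begin{equation}\label{size}
\|\beta^{\pm1}\alpha^n\|=O\big(|\gamma|^{\pm(k+1)/2+n-(d-1)}\big).
\end{equation}
As long as $c_0=\dots=c_k=0$, the term $d-1$ may be omitted. So at every step $\beta\to0$ as $\gamma\to0$. Choosing the successive $\gamma$ small enough, we get $Y^m=0$ and the first inequality in (a).

The new ratio in (b) is $y_k=\gamma/\beta|_{z=0}$, so $y_k^2=-\gamma^{1-k}\chi_2(\gamma)|_{z=0}$. For $k=1$ this is $-1$. For $k\ge2$ it takes every argument as $\gamma$ runs over a small circle. The sign of $\beta$ is free, and the earlier ratios change little. Hence (b) can be arranged.

To prove (c), define $\pi_j\in R[t]$ by $\pi_{-1}=0$, $\pi_0=1$ and $\beta_{j+1}\pi_{j+1}=(t-\alpha_j)\pi_j-\beta_j\pi_{j-1}$. The map $x\mapsto\sum x_j\pi_j$ is an isomorphism of $R^m$ onto $R[t]/(t^m)$ which turns $Y$ into multiplication by $t$. Thus $x\in Y^{2d}R^m$ if and only if $\sum x_j\pi_j\equiv0 \pmod{t^{2d}}$. At each of the last two steps the new characteristic polynomial is divisible by $t^{m-d}$, so
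\begin{equation}\label{pi}
\pi_k\equiv\beta\,\pi_{k-1}\,(t-\alpha)^{-1}\pmod{t^{2d}}.
\end{equation}
At the step $k=m-2$, (\ref{size}) shows that the right side is $O(|\gamma|^{(m-1)/2-3d+1})$, which tends to $0$. Meanwhile $\pi_0,\dots,\pi_{2d-1}$ tend to a basis of $R[t]/(t^{2d})$. Hence $\pi_{m-2}\equiv\sum_{j<2d}r_j\pi_j$ with $r_j$ as small as we wish, and this persists after the last step. Since $r(a-\sum r_jf_j)\in M$, the second inequality in (c) follows.

At the last step take $\Lambda=|\gamma|^{d-m/2}$. Then $\Lambda\|\beta\|=O(|\gamma|)$ by (\ref{size}). The polynomial $\pi_{m-2}$ is invertible modulo $t^{2d}$, and its inverse stays bounded as $\gamma\to0$, since at $t=z=0$ it tends to a non-zero coordinate of the previous kernel vector. Let $x\in Y^{2d}R^m$. Divide the congruence $\sum x_j\pi_j\equiv0$ by $\pi_{m-2}$, use (\ref{pi}) and take the coefficient of $t^{2d-1}$. This gives $\|\beta\alpha^{-2d}x_{m-1}\|\le C\|(1-P_b)x\|$. By (\ref{size}), $\Lambda^{-1}\|x_{m-1}\|\le C'|\gamma|\,\|(1-P_b)x\|$, which completes the proof.
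\end{proof}

From the matrix $Y$ of Lemma \ref{jacobi} we form two block Jacobi matrices with $2\times2$ blocks:
$$Y^{(1)}=\diag(1,3)\otimes Y,\qquad Y^{(2)}=\mathcal G\,(I\otimes Y)\,\mathcal G,$$
where
$$\mathcal G=I\otimes(1-P_b)+g\otimes P_b,\qquad g=\begin{pmatrix}0&\Lambda\\ \Lambda^{-1}&0\end{pmatrix}.$$
Note that $\mathcal G^2=1$. So $Y^{(2)}$ is similar to $I\otimes Y$, and differs from it only in the last link, which is $\beta_{m-1}g$.

Consider a complex block Jacobi matrix with $2\times2$ blocks, regular links and zero $m$-th power. It annihilates a unique block column $(\xi_j)$ with $\xi_0=I$, and a unique block row $(\eta_j)$ with $\eta_0=I$. We call it {\it good} if all $\xi_j,\eta_j$ are invertible and all zeros $y$ of $\det(\xi_{j-1}+y\xi_j)$ and $\det(\eta_{j-1}+y\eta_j)$, $1\le j<m$, lie in the open upper half-plane.

\begin{lemma}\label{good}
Each of $Y^{(1)},Y^{(2)}$ is a limit of block Jacobi matrices $Y$ over $R$ for which $Y^m=0$ and $Y_0$ is good.
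\end{lemma}

\begin{proof}
By Lemma \ref{jacobi}(b), the conditions concerning the indices $j\le m-2$ already hold. Let $\alpha,\beta$ be the last diagonal block and the last link. At $z=0$ the eigenvalues of $\alpha^{-1}\beta$ are real and non-zero. Replace $\beta$ by $\beta-i\theta\alpha$ with small $\theta>0$, and restore the equation $G=0$ by Lemma \ref{submersion}(b). For $j=m-1$ the zeros of both determinants are the reciprocals of the eigenvalues of $\alpha^{-1}\beta-i\theta$ at $z=0$, so they lie in the upper half-plane. The new last link is regular. For $Y^{(1)}$ this follows by continuity; for $Y^{(2)}$ the link is invertible and has non-zero trace.
\end{proof}

Let $B$ be a finite Blaschke product. Define a linear map $D_B$ on $\End\cK_B$ by
$$D_B\big(\langle\cdot,\eta\rangle\xi\big)=B\bar\zeta\,\xi\bar\eta,$$
and apply it entrywise to $M_2\otimes\End\cK_B$. Since $B\bar\zeta\bar\eta\in\cK_B$, both $D_B(L)$ and $\zeta D_B(L)$ belong to $\cK_{B^2}=\cK_B\oplus B\cK_B$. Let $\cT_B$ be the annihilator of $\ker D_B$ under the trace pairing. This is the space of truncated Toeplitz operators on $\cK_B$, see \cite{Sa}.

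\begin{lemma}\label{blaschke}
Let $m\ge3$ be odd. There is a sequence of Blaschke products $B$ of degree $m$, with $B(0)=0$ and $0<B'(0)\to1$, and there are unitary identifications of $\cK_B$ with $\C^m$ under which $1=(a+b)/\sqrt2$, such that the following holds along the sequence.

(a) $\cT_B$ tends to the space of complex Jacobi matrices.

(b) Let $Y_B\in M_2\otimes\End\cK_B$ have type $(m,m)$ and tend to a good matrix. Then eventually the equation $D_B(X)+\zeta D_B(X')=0$ has only the zero solution in the commutant of $Y_B$, and $\det D_B(Y_B^{m-1})$ is a non-zero function with at least $4m-4$ zeros in $\D$.
\end{lemma}

\begin{proof}
Let $\kappa\to0$, $\kappa_j=\kappa^{m-2-j}$ for $j\le m-2$, and $\kappa_{m-1}=1$. Put $q(x)=\prod_j(x+i\kappa_j)$ and $B_0(x)=\prod_j(x-i\kappa_j)/q(x)$. The model space of $B_0$ in the upper half-plane consists of the functions $p/q$, $\deg p<m$. Let $\nu_j$ be the norm of $x^j/q$ in $L^2(\mathbb R)$. The main contribution to it comes from $|x|\asymp\kappa_j$, so
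$$\nu_j^2\asymp\kappa_j^{-1}\prod_{l>j}\kappa_l^{-2},\qquad r_j:=\nu_j/\nu_{j-1}\asymp\sqrt{\kappa_{j-1}\kappa_j}.$$
Thus $r_j/r_{j+1}\to0$ for $j\le m-2$. Also $r_{m-1}\to1$, since $\nu_{m-2}^2$ and $\nu_{m-1}^2$ both tend to $\pi/2$. With $\mu_n=\nu_{\lfloor n/2\rfloor}\nu_{\lceil n/2\rceil}$ we obtain
\begin{equation}\label{convex}
\mu_{i+j}/(\nu_i\nu_j)\to0\quad(|i-j|\ge2),\qquad \mu_n/\mu_{n-1}=r_{\lceil n/2\rceil}.
\end{equation}

Let $x(\zeta)$ be a M\"obius map of $\D$ onto the upper half-plane, and $x_0=x(0)$. Compose $B_0(x(\zeta))$ with an automorphism of $\D$ to get $B$ with $B(0)=0$ and
$$B'(0)=2\,\mathrm{Im}\,x_0\,|B_0'(x_0)|/(1-|B_0(x_0)|^2).$$
For fixed $\kappa$ this tends to $1$ as $x_0\to1$. So we can let $x_0\to1$ along our sequence in such a way that $B'(0)\to1$. The standard unitary map between the Hardy spaces, followed by the Crofoot transform \cite{Cr}, carries $p/q$ to $\rho(\zeta)p(x(\zeta))$ and is unitary onto $\cK_B$; here $\rho$ is holomorphic and has no zeros in $\D$. Put $h_j=\rho x^j/\nu_j$.

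The product $\langle h_i,h_j\rangle$ is $0$ for odd $i+j$, and is $\mu_{i+j}/(\nu_i\nu_j)$ for even $i+j$. So the basis $(h_j)$ is asymptotically orthonormal. Next, $\langle h_j,1\rangle=\rho(0)x_0^j/\nu_j$. Taking $\rho(0)>0$, we get $\|1-(h_{m-2}+h_{m-1})/\sqrt2\|\to0$. Hence there are orthonormal bases $(f_j)$ with $\|f_j-h_j\|\to0$ and $1=(f_{m-2}+f_{m-1})/\sqrt2$. They give the required identifications.

The function $B\bar\zeta\bar\rho/\rho$ multiplies each $h_j$ into $\cK_B$, so it is constant. Therefore, for $X=\sum X_{ij}\otimes\langle\cdot,h_j\rangle h_i$,
$$D_B(X)=\mathrm{const}\cdot\rho^2\,p_X(x),\qquad p_X(x)=\sum_{i,j}X_{ij}\frac{x^{i+j}}{\nu_i\nu_j}.$$
It follows that $\cT_B$ consists of the operators $L$ with $\langle Lh_i,h_j\rangle=c_{i+j}\mu_{i+j}/(\nu_i\nu_j)$, where the $c_n$ are arbitrary. Now (\ref{convex}) gives (a).

Let us prove (b). By (\ref{convex}), the coefficient of $x^n$ in $p_X$ is $\mu_n^{-1}(\sigma_n(X)+o(\|X\|))$. By Lemma \ref{submersion}(a) and compactness, eventually $\|X\|\le C\max_{n<m}\|\sigma_n(X)\|$ on the commutant of $Y_B$. Reversing the order of the basis, we also get $\|X\|\le C\max_{n\ge m-1}\|\sigma_n(X)\|$. After an invertible linear change of the pair $(X,X')$, our equation becomes $p_X+xp_{X'}=0$. Let $m=2l+1$. The coefficients of $x^n$ with $n<m$ give $\|X\|\le C'r_l\|X'\|$. Those with $n\ge m$ give $\|X'\|\le C'\|X\|/r_{l+1}$. Since $r_l/r_{l+1}\to0$, eventually $X=X'=0$.

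Finally, $X=Y_B^{m-1}$ has rank two, and so has its limit. Hence $X_{ij}=\xi_i^Bc^B\eta_j^B$, where $\xi_i^B\to\xi_i$, $\eta_j^B\to\eta_j$ and $c^B$ is invertible. Thus
$$p_X=\Big(\sum_i\xi_i^Bx^i/\nu_i\Big)\,c^B\,\Big(\sum_j\eta_j^Bx^j/\nu_j\Big).$$
Substitute $x=r_jy$ in the first factor and multiply it by $\nu_{j-1}r_j^{1-j}$. It then tends to $y^{j-1}(\xi_{j-1}+y\xi_j)$. By Hurwitz's theorem, its determinant has two zeros of size $\asymp r_j$ in the upper half-plane, for each $j=1,\dots,m-1$. The same holds for the last factor.
\end{proof}

\section{Main results}

For a finite Blaschke product $B$, the map $x\otimes\xi\mapsto(x\circ B)\xi$ identifies $H\otimes\cK_B$ with $H$ and $H_-\otimes\cK_B$ with $H_-$. Under this well known identification (cf.\ \cite{Co}) the operators (\ref{ops}) of the symbol $\varphi\circ B$ become $\Gamma_\pm\otimes I$, $K\otimes I$ and $T\otimes I$. For $\xi\in\cK_B$ put $S_\xi x=x\otimes\xi$. Operators on $H$ or $V$ act componentwise on $H\oplus H$ or $V\oplus V$. For an admissible symbol we set
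$$E=eK,\qquad \cJ=\mathrm{span}\{T^j:j\ge10\}.$$
The spaces $\cJ$ and $e\cJ$ are finite-dimensional and consist of finite rank operators.

\begin{theorem}\label{step}
Let $\varphi$ be admissible, $\delta>0$ and $i\in\{1,2\}$. There are a finite Blaschke product $B$ with $B(0)=0$ and $B'(0)>1-\delta$, orthonormal vectors $a,b\in\cK_B$ with $(a+b)/\sqrt2=1$, and an admissible $\varphi'$ with the following properties.

(a) $\|\varphi'-\varphi\circ B\|_\infty<\delta$.

(b) For $X_a,X_b\in\cJ$, and if $i=1$ for all $X_a,X_b\in\cJ+e\cJ$,
$$\dist\big(S_aX_aS_a^*+S_bX_bS_b^*,\ \cJ'\big)\le\delta\max(\|X_a\|,\|X_b\|).$$

(c) $E'$ is within $\delta$ of $E\otimes I$ if $i=1$, and of $E\otimes(1-P_b)+(K-E)\otimes P_b$ if $i=2$.

(d) If $i=2$, then $A'$ has an invariant subspace $M\subset e'V'$ such that
$$\|S_b^*x\|\le\delta\|x\|\quad(x\in M),\qquad \dist(S_ay,M)\le\delta\|y\|\quad(y\in eV).$$
\end{theorem}

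\begin{proof}
Let $d$ be the order of $\varphi$. The Jordan basis identifies $V$ with $R^2$, so $M_2(R)\otimes M_m$ acts on $V\otimes\C^m$. The coefficient norms are equivalent to the Hilbert space norms with constants independent of $m$. We make four successive choices, each as accurate as we please in terms of $\varphi$, $\delta$ and the preceding ones.

First take $Y^{(i)}$ from Lemma \ref{jacobi}. Then approximate it as in Lemma \ref{good}. Then take $B$ far out in the sequence of Lemma \ref{blaschke}. By Lemmas \ref{submersion}(b) and \ref{blaschke}(a) and the implicit function theorem, we obtain
$$Y\in M_2(R)\otimes\cT_B,\qquad Y^m=0,$$
such that $Y$ is close to $Y^{(i)}$ and $Y_0$ satisfies the conclusions of Lemma \ref{blaschke}(b). The fourth choice is that of the number $\varepsilon$ below.

\medskip
{\it First order perturbations.} Let $\psi$ be a $2\times2$ polynomial in $1/\zeta$ without constant term. The symbol $\varphi\circ B+\varepsilon\psi$ has $\Gamma'_+=\Gamma_+\otimes I$ and $V'=V\otimes\cK_B$. So its map $D'$ does not depend on $\varepsilon$ or $\psi$. Its operator on $V'$ is
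$$A_\varepsilon=A\otimes I+\varepsilon X_\psi,\qquad X_\psi=\Gamma'_+Q\psi|_{V'}.$$
The operator $Z_\varepsilon=A_\varepsilon^d/\varepsilon$ is a polynomial in $\varepsilon$, and
$$Z_0=\sum_{j<d}(A\otimes I)^jX_\psi(A\otimes I)^{d-1-j}.$$
We claim that $\psi\mapsto Z_0$ maps onto $M_2(R)\otimes\cT_B$.

For a Jordan block $J$ of size $d$ and any $X\in M_d$ we have $\sum_jJ^jXJ^{d-1-j}=\sum_j\tr(J^{d-1-j}X)J^j$, as one checks on matrix units. Hence $Z_0\in M_2(R)\otimes\End\cK_B$, and for $\Xi$ in this algebra the number $\tr(\Xi X_\psi)$ is the coefficient of $z^{d-1}$ in the $R$-valued trace of $\Xi Z_0$. This coefficient is a non-degenerate pairing on the algebra. By (\ref{trace}), the annihilator of the set of all $Z_0$ is $\{\Xi:D'(\Xi)=0\}$. The identity $\oint(f\circ B)B\bar\zeta\xi\bar\eta=\langle\xi,\eta\rangle\oint f$, valid for $\xi,\eta\in\cK_B$, gives
\begin{equation}\label{tensor}
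D'(C\otimes L)=(D(C)\circ B)\,D_B(L).
\end{equation}
Let $(C_n)$ be a basis of $M_2(R)$ over $\C$. By (A3) the functions $D(C_n)$, $\zeta D(C_n)$ are linearly independent. In view of the identification $H^2=H^2\otimes\cK_B$, this means that
\begin{equation}\label{indep}
\sum_n(D(C_n)\circ B)\,g_n=0,\quad g_n\in\cK_B\oplus B\cK_B\qquad\Longrightarrow\qquad\text{all } g_n=0.
\end{equation}
So the annihilator is $M_2(R)\otimes\ker D_B$, and the claim follows.

\medskip
{\it Nilpotency.} Let $\psi$ range over a finite-dimensional space which is mapped onto $M_2(R)\otimes\cT_B$, and let $\psi_0$ give $Z_0=Y$. Now $\iota v=u_0v\otimes f_0$. For $(\psi,\varepsilon)$ near $(\psi_0,0)$ the columns of
\begin{equation}\label{basis}
A_\varepsilon^jZ_\varepsilon^k\iota\qquad(j<d,\ k<m)
\end{equation}
form a basis of $V'$. The coordinates of $Z_\varepsilon^m\iota$ in this basis are holomorphic in $(\psi,\varepsilon)$ and equal $G(Z_0)$ at $\varepsilon=0$. The restriction of $G$ to $M_2(R)\otimes\cT_B$ is a submersion at $Y$. So there are $\psi_\varepsilon\to\psi_0$ for which these coordinates vanish. From now on $\psi=\psi_\varepsilon$ and $\varphi_\varepsilon=\varphi\circ B+\varepsilon\psi_\varepsilon$.

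For small $\varepsilon\ne0$ the operator $A_\varepsilon$ has type $(dm,dm)$, and its Jordan basis $A_\varepsilon^n\iota$ differs from (\ref{basis}) only by scalar factors. Therefore the action of each $c\in M_2$ on $V'$ has a limit as $\varepsilon\to0$, namely
\begin{equation}\label{action}
z^jY^k\iota v\mapsto z^jY^k\iota cv.
\end{equation}

\medskip
{\it Admissibility.} The basis $A_\varepsilon^jZ_\varepsilon^kc$ of the commutant of $A_\varepsilon$, where $c$ runs over the matrix units, tends to a linearly independent family in $M_2(R)\otimes\End\cK_B$ commuting with $Y$. So to prove (A3) for small $\varepsilon$, it suffices to consider $\Xi=\sum z^j\Xi_j$ and $\Xi'=\sum z^j\Xi'_j$ which commute with $Y$ and satisfy $D'(\Xi)+\zeta D'(\Xi')=0$. By (\ref{tensor}) and (\ref{indep}), $D_B(\Xi_j)+\zeta D_B(\Xi'_j)=0$ for all $j$. The first non-zero pair $(\Xi_j,\Xi'_j)$ would commute with $Y_0$, contrary to Lemma \ref{blaschke}(b). Hence $\Xi=\Xi'=0$.

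Put $U_\varepsilon=A_\varepsilon^{d-1}Z_\varepsilon^{m-1}\iota$. Let $\iota\otimes W_\varepsilon$ be the first term in the expansion of $\Gamma'_+$ in the basis (\ref{basis}). These functions have limits $U_0,W_0$, and by (\ref{tensor})
$$U_0W_0=D'(z^{d-1}Y_0^{m-1})=(U\circ B)\,D_B(Y_0^{m-1})\,(W\circ B).$$
The determinant of the right side is non-zero and has at least $(4d-4)m+4m-4=4dm-4$ zeros in $\D$. By Lemma \ref{degree}(a), each of $\det U_0$, $\det W_0$ has exactly $2dm-2$ zeros in $\D$ and none on $\T$. The same is then true for small $\varepsilon$, which gives (A2).

It remains to adjust the rank of $\Gamma_-$. Put
$$F_\varepsilon=Q(\varphi_\varepsilon U_\varepsilon),\qquad \varphi'=\varphi_\varepsilon-Q(F_\varepsilon U_\varepsilon^{-1}).$$
The columns of $U_0$ lie in $\ker A\otimes\cK_B$, on which $\Gamma_-\otimes I$ vanishes. So $F_\varepsilon\to0$ uniformly on an annulus around $\T$, and $\varphi'\to\varphi\circ B$ uniformly on $\T$. The columns of $F_\varepsilon$ lie in $\ker\Gamma'_+$, which is invariant under multiplication by $1/\zeta$. By Lemma \ref{degree}(a), $F_\varepsilon U_\varepsilon^{-1}x\in\ker\Gamma'_+$ for all $x\in V'$. Thus the passage from $\varphi_\varepsilon$ to $\varphi'$ changes neither $\Gamma'_+$ nor $A_\varepsilon$. Moreover $\Gamma'_-$ vanishes on $U_\varepsilon H$, so $2dm-2=\rank A_\varepsilon\le\rank\Gamma'_-\le2dm-2$. Hence $\varphi'$ is admissible and (a) holds.

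\medskip
{\it Properties (b)--(d).} By Lemma \ref{jacobi}(a), $Y$ is as close as we wish to $zL$, where $L=\diag(1,3)\otimes(P_a+2P_b)$ if $i=1$, and $L=I\otimes(P_a+2P_b)$ if $i=2$. The non-zero eigenvalues of $L$ are $1,2,3,6$ or $1,2$ respectively. Let $\Pi$ be $I\otimes P_a$ or $I\otimes P_b$; if $i=1$, it may also be $e\otimes P_a$ or $e\otimes P_b$. Then $\Pi=\sum_{n=1}^4\gamma_nL^n$ with absolute constants $\gamma_n$. For $l\ge5$, as $\varepsilon\to0$,
$$\sum_{n=1}^4\gamma_n\varepsilon^{-n}K'^{\,l-n+dn}
=\sum_{n=1}^4\gamma_nA_\varepsilon^{l-1-n}Z_\varepsilon^nK'
\ \longrightarrow\ \sum_{n=1}^4\gamma_nz^{l-1-n}Y^n(K\otimes I).$$
The limit is close to $\Pi(K^l\otimes I)$, and all exponents on the left are at least $5$. Since $T^2=K\oplus K$, this approximates $\Pi(T^{2l}\otimes I)$ by elements of $\cJ'$. Multiplying by $T'$, which tends to $T\otimes I$, we treat the odd powers. Only finitely many powers of $T$ are non-zero, so (b) follows.

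The map (\ref{action}) depends continuously on $Y$. For $c=\diag(1,0)$ it is $e\otimes I$ when $Y=Y^{(1)}$. When $Y=Y^{(2)}$ it is $\mathcal G(e\otimes I)\mathcal G=e\otimes(1-P_b)+(1-e)\otimes P_b$. This gives (c).

For (d) take $M=Z_\varepsilon^{2d}e'V'$. It is spanned by the first columns of (\ref{basis}) with $k\ge2d$. So it is close to the span of the same columns for $\varepsilon=0$ and $Y=Y^{(2)}$. That span is the space of Lemma \ref{jacobi}(c), with its last coordinate placed in $(1-e)V$ and the others in $eV$. The estimates follow.
\end{proof}

\bigskip

{\bf The proof of Theorem \ref{root}.} Let $\varphi_1=\zeta I$. Given $\varphi_k$, choose $\delta_k>0$ and apply Theorem \ref{step}, with $i=2$ if $k$ is odd and with $i=1$ if $k$ is even. For even $k$ follow this by Lemma \ref{enlarge} at a point $\lambda_k$, where the $\lambda_k$ run through a countable dense subset of $\D$, each value being taken infinitely often. Call the result $\varphi_{k+1}$. Property (b) involves only finitely many polynomials in $T'$, and the perturbation in Lemma \ref{enlarge} is arbitrarily small. So we may assume that (a)--(c), and (d) for odd $k$, hold for the pair $\varphi_k,\varphi_{k+1}$ with $\delta=\delta_k$. Denote the corresponding objects by $B_k$, $S_{k,a}$, $S_{k,b}$ and $M_{k+1}$.

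For $n>k$ put
$$\Theta_{k,n}=B_k\circ\dots\circ B_{n-1},\qquad C_{k,n}x=x\circ\Theta_{k,n},\qquad \eta_k=\prod_{j\ge k}(1+\delta_j)-1.$$
The operators $C_{k,n}$ are isometries, $C_{k,k+1}=(S_{k,a}+S_{k,b})/\sqrt2$, and
\begin{equation}\label{tail}
\|\varphi_n-\varphi_k\circ\Theta_{k,n}\|_\infty\le\eta_k,\qquad
\|\Theta_{k,n}-\zeta\|_2^2=2-2\Theta_{k,n}'(0)\le2\eta_k.
\end{equation}
All $\delta_j$ with $j\ge k$ are chosen after $\varphi_k$. So $\eta_k$ can be made as small as we wish in terms of $\varphi_1,\dots,\varphi_k$. We require that $\eta_k\le1/k$ and that, for all $n>k$, the following hold.

\smallskip
(i) $\|\varphi_n-\varphi_k\|_2\le1/k$. If $\varphi_k$ was obtained from Lemma \ref{enlarge}, fix preimages which approximate the functions in that lemma within $1/k$, for the two basis vectors $v$. Then for $\varphi_n$ they give approximations within $2/k$.

(ii) $\|K_n^N\|\le k^{-N}$ for a fixed $N=N(k)$ with $K_k^N=0$.

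(iii) For a fixed linear map $X\mapsto p_X$ from $\cJ_k$ to polynomials, with $p_X(T_k)=X$, we have $\|p_X(T_n)-X\otimes I\|\le\|X\|/k$. Here $H$ is identified with $H\otimes\cK_{\Theta_{k,n}}$.

(iv) If $\|x\|,\|y\|\le2$ and $|\langle Xx,y\rangle|\le6\eta_k\|X\|$ for all $X\in e_k\cJ_k$, then there are $x',y'$ within $1/k$ of $x,y$ such that $\langle Xx',y'\rangle=0$ for all $X\in e_k\cJ_k$.
\smallskip

\noindent Conditions (i)--(iii) can be met by (\ref{tail}). Condition (iv) can be met by compactness, because all operators of $e_k\cJ_k$ and their adjoints have ranges in one finite-dimensional space.

The symbols $\varphi_k$ are uniformly bounded and converge in $L^2$ to some $\varphi\in L^\infty(\T;M_2)$. Hence the operators (\ref{ops}) and their transposes converge strongly. By (i), the operators $\Gamma_\pm$ and $\Gamma_\pm^\top$ have dense ranges. So $\Gamma_\pm$ and $K$ are injective with dense ranges. By (ii), $K$ and $T$ are quasinilpotent. By (\ref{tail}),
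\begin{equation}\label{comp}
\sup_{n>k}\|C_{k,n}x-x\|\to0\qquad(k\to\infty)
\end{equation}
for polynomials $x$, and hence for all $x$. In particular $S_{k,a}^*$ and $S_{k,b}^*$ tend strongly to $2^{-1/2}I$.

By (c), the number $\max(\|E_k\|,\|K_k-E_k\|)$ increases by $O(\delta_k)$ at the $k$-th step, so the $E_k$ are bounded. Also by (c), the operator $C_{k,k+1}^*E_{k+1}C_{k,k+1}$ is within $\delta_k$ of $K_k/2$ for odd $k$, and of $E_k$ for even $k$. Therefore
\begin{equation}\label{half}
E_k\to K/2\quad\text{in the weak operator topology.}
\end{equation}

Suppose that $T$ is not transitive. Then there are unit vectors $x,y\in H\oplus H$ with $\langle p(T)x,y\rangle=0$ for all polynomials $p$. Let $X\in\cJ_n$, $\|X\|\le1$ and $N>n$. Then $\langle Xx,y\rangle=\langle(X\otimes I)C_{n,N}x,C_{n,N}y\rangle$. By (iii) this differs from $\langle p_X(T_N)x,y\rangle$ by at most $1/n+\|C_{n,N}x-x\|+\|C_{n,N}y-y\|$. Letting $N\to\infty$ and using (\ref{comp}), we get
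\begin{equation}\label{small}
\sup\{|\langle Xx,y\rangle|:X\in\cJ_n,\ \|X\|\le1\}\to0\qquad(n\to\infty).
\end{equation}

Fix an even $k$ and let $n>k$. For a word $\omega=(\omega_k,\dots,\omega_{n-1})$ in the letters $a,b$ put
$$S_\omega=S_{n-1,\omega_{n-1}}\cdots S_{k,\omega_k},\qquad
x_\omega=2^{(n-k)/2}S_\omega^*x,\qquad y_\omega=2^{(n-k)/2}S_\omega^*y.$$
The $S_\omega$ are isometries with orthogonal ranges. Take any $X_\omega$ in the unit ball of $e_k\cJ_k$, and apply (b) successively at the steps $k,\dots,n-1$. At each step the errors belonging to different remaining words act on orthogonal subspaces. So $\sum_\omega S_\omega X_\omega S_\omega^*$ is within $\eta_k$ of $\cJ_n$. By (\ref{small}), for large $n$ the average over $\omega$ of
$$\mu(\omega)=\sup\{|\langle Xx_\omega,y_\omega\rangle|:X\in e_k\cJ_k,\ \|X\|\le1\}$$
is at most $2\eta_k$.

The average of $x_\omega$ is $C_{k,n}^*x$, and the average of $\|x_\omega\|^2$ is at most $1$. Hence the average of $\|x_\omega-x\|^2$ is at most $\|C_{k,n}x-x\|^2$, and similarly for $y$. By Chebyshev's inequality there is a word $\omega$ with $\mu(\omega)\le6\eta_k$ and
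$$\|x_\omega-x\|^2+\|y_\omega-y\|^2\le3\big(\|C_{k,n}x-x\|^2+\|C_{k,n}y-y\|^2\big).$$
Using (\ref{comp}) and (iv), we obtain vectors $x_k\to x$ and $y_k\to y$, indexed by large even $k$, such that $y_k$ is orthogonal to the space
$$L_k=\mathrm{span}\{e_kT_k^jx_k:j\ge10\}.$$

The restriction of $K_k$ to $e_kV_k$ is a single nilpotent Jordan block. Hence so is the restriction of $T_k$ to $e_kV_k\oplus e_kV_k$, and its invariant subspaces form a chain. Both $L_k$ and $M_k\oplus M_k$ belong to this chain.

Suppose first that $L_k\subset M_k\oplus M_k$ for infinitely many $k$. Let $u_k$ be one of the two components of $x_k$, and $u$ the same component of $x$. The bounded vectors $E_kK_k^4u_k$ lie in $M_k$. So $S_{k-1,b}^*E_kK_k^4u_k\to0$ by (d), and then by (c)
$$(K_{k-1}-E_{k-1})\,S_{k-1,b}^*K_k^4u_k\to0.$$
By (\ref{half}) the weak limit of the left side is $2^{-3/2}K^5u$. Since $K$ is injective, $u=0$. Thus $x=0$, which is impossible.

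Therefore $L_k\supset M_k\oplus M_k$ for all large even $k$, and each component $v_k$ of $y_k$ is orthogonal to $M_k$. Let $v$ be the same component of $y$. By (d), for every $u\in H$,
$$\langle E_{k-1}u,S_{k-1,a}^*v_k\rangle=\langle S_{k-1,a}E_{k-1}u,v_k\rangle\to0.$$
By (\ref{half}) the left side tends to $2^{-3/2}\langle Ku,v\rangle$. Since $K$ has dense range, $v=0$. Thus $y=0$, a contradiction. \hfill$\square$

\bigskip

{\bf The proof of Theorem \ref{main}.} Take $\varphi$ from Theorem \ref{root} and put
$$\Phi=\begin{pmatrix}\varphi&I\\-\varphi^2&-\varphi\end{pmatrix}.$$
Then $\Phi^2=0$ and
$$\begin{pmatrix}1&0\\T_\varphi&1\end{pmatrix}T_\Phi\begin{pmatrix}1&0\\-T_\varphi&1\end{pmatrix}
=\begin{pmatrix}0&1\\-K&0\end{pmatrix}.$$
The last operator is similar to $iT$. \hfill$\square$

\medskip

The Cayley and Fourier transforms carry Toeplitz operators unitarily to Wiener--Hopf operators, so we obtain:

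\begin{corollary}
There is a transitive Wiener--Hopf operator with bounded symbol on $L^2(\mathbb R_+;\C^4)$.
\end{corollary}

\begin{corollary}\label{hankel}
There are $h_0,h_1,\ldots\in M_4$ such that the block Hankel matrix $(h_{i+j})$ defines a bounded transitive operator on $\ell^2(\C^4)$.
\end{corollary}

\begin{proof}
Take $\varphi$ from Theorem \ref{root}. Define $X:H\oplus H\to H\oplus H_-$ and $Y:H\oplus H_-\to H\oplus H$ by $X(x_1,x_2)=(x_2,\Gamma_-x_1)$ and $Y(x,y)=(x,\Gamma_+y)$. Then $YX=T$ and
$$XY=\begin{pmatrix}0&\Gamma_+\\ \Gamma_-&0\end{pmatrix}.$$
In the bases $\zeta^j$ and $\zeta^{-j-1}$, $j\ge0$, this is a block Hankel matrix with $4\times4$ blocks. Let $L\ne\{0\}$ be a closed invariant subspace of $XY$. Since $Y$ is injective, $YL$ is a non-zero $T$-invariant linear space, so it is dense. Since $X$ has dense range, $XYL$ is dense as well. But $XYL\subset L$, so $L$ is the whole space.
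\end{proof}

\section{Concluding remarks and problems}

The symbol in Theorem \ref{main} is necessarily discontinuous. Otherwise $T_\Phi^2$ would be compact, and a polynomially compact operator has an invariant subspace by the theorem of Bernstein and Robinson \cite{BR}.

The size $4$ comes from two doublings. The symbol $\varphi$ is a $2\times2$ matrix so that $A$ can have two Jordan blocks, which the involution $g$ interchanges with very unequal weights. The second doubling turns the product of Hankel operators $K$ into a Toeplitz operator.

We leave the following questions open.

\bigskip

Q1. Is there a transitive Toeplitz operator with a scalar symbol?

\medskip

The spectrum of a scalar Toeplitz operator contains the essential range of its symbol. So no non-zero operator of this kind is quasinilpotent, and approximation by nilpotent Toeplitz operators is not available.

\bigskip

Q2. Is there a transitive Toeplitz operator with a $2\times2$ or a $3\times3$ symbol?

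\bigskip

Q3. Can a block Toeplitz operator with a continuous symbol be transitive?

\bigskip

Q4. Does Corollary \ref{hankel} hold with scalar entries $h_j$?

\begin{thebibliography}{99}

\bibitem{Ba} C. Badea, Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces, arXiv:2612.11974 (2026).

\bibitem{BO} C. Badea, R. O'Loughlin, On the third problem of Halmos: a counterexample with annular spectrum, arXiv:2612.39388 (2026).

\bibitem{BR} A. R. Bernstein, A. Robinson, Solution of an invariant subspace problem of K. T. Smith and P. R. Halmos, Pacific J. Math. 16 (1966), 421--431.

\bibitem{Cl} Claude (Anthropic), A counterexample to the invariant subspace problem on $\ell^2$, preprint, Hexagon 2612.00240v1 (2026).

\bibitem{Co} C. C. Cowen, On equivalence of Toeplitz operators, J. Operator Theory 7 (1982), 167--172.

\bibitem{Cr} R. B. Crofoot, Multipliers between invariant subspaces of the backward shift, Pacific J. Math. 166 (1994), 225--246.

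\bibitem{MT} V. M\"uller, Yu. Tomilov, Invariant subspaces for operators with spectrum containing the boundary of the numerical range, arXiv:2606.22715 (2026).

\bibitem{Pe} V. V. Peller, Invariant subspaces for Toeplitz operators, Zap. Nauchn. Sem. LOMI 126 (1983), 170--179.

\bibitem{Sa} D. Sarason, Algebraic properties of truncated Toeplitz operators, Oper. Matrices 1 (2007), 491--526.

\bibitem{Tao} T. Tao, A motivated explanation of the negative solution to the invariant subspace problem, arXiv:2612.21477 (2026).

\bibitem{YJB} D. C. Youla, H. A. Jabr, J. J. Bongiorno, Modern Wiener--Hopf design of optimal controllers, Part II: The multivariable case, IEEE Trans. Automat. Control 21 (1976), 319--338.

\bibitem{Sq} Multiplication operators as explicit counterexamples to the $T^2$ problem of Halmos, preprint, arXiv:2612.37462 (2026).

\bibitem{Pos} The invariant subspace problem for positive operators on $\ell^2$, preprint, arXiv:2612.21359 (2026).

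\end{thebibliography}

\end{document}
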